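\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=27mm]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\renewcommand{\labelenumi}{\textup{\roman{enumi})}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\QCoh}{QCoh}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spd}{Spd}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\EP}{EP}
\DeclareMathOperator*{\colim}{colim}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\SL}{\mathrm{SL}}
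\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Bun}{\mathrm{Bun}}
\newcommand{\Hck}{\mathrm{Hck}}
\newcommand{\at}{\mathrm{at}}
\newcommand{\LG}{{}^L G}
\newcommand{\hG}{\widehat{G}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}

\title{Lefschetz trace formula and $L$-parameters\\ of discrete series representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every connected reductive group over a $p$-adic field, we prove that the Fargues-Scholze parameter of a discrete series representation is the semisimplification of a unique discrete $L$-parameter. Consequently every irreducible representation has an $L$-parameter with monodromy, which detects temperedness and square-integrability. The proof combines the Lefschetz trace formula with a connection on the category of sheaves on $\Bun_G$ over the stack of $L$-parameters.
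\end{abstract}

\section{Introduction}
Let $G$ be a connected reductive group over a finite extension $F$ of $\Q_p$. The local Langlands conjecture attaches to an irreducible smooth representation $\pi$ of $G(F)$ an $L$-parameter $\phi_\pi\colon W_F\times\SL_2\to\LG$. Two of its basic requirements (\cite[\S 10]{Bor}) are that $\pi$ is essentially square-integrable exactly when $\phi_\pi$ is discrete, and tempered exactly when $\phi_\pi$ is bounded.

For supercuspidal representations of $\GL_d(F)$, Harris and Taylor \cite{HT} realized the correspondence in the cohomology of the Lubin-Tate tower. Following Faltings \cite{Fal}, Strauch \cite{Str} studied this cohomology by the Lefschetz trace formula. Mieda \cite{Mie} turned the method into an identity of characters on the elliptic set, which covers all discrete series representations. Hansen, Kaletha and Weinstein \cite{HKW} extended this identity to the spaces of local shtukas for any $G$. The Lefschetz formulas in these works do not involve the Weil group.

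Fargues and Scholze \cite{FS} used the action of the Weil group on the same spaces to define a semisimple parameter $\varphi_\pi\colon W_F\to\LG$ for every $\pi$. It is expected to be the semisimplification of $\phi_\pi$, where
\[
 \phi^{\mathrm{ss}}(w)=\phi(w,d_w),\qquad d_w=\mathrm{diag}\bigl(\lvert w\rvert^{1/2},\lvert w\rvert^{-1/2}\bigr).
\]
Their construction gives neither the factor $\SL_2$ nor a relation with the growth of the matrix coefficients of $\pi$. Our main theorem supplies both.

\begin{thm}[Theorem \ref{thm:main}]\label{thm:intro}
 Let $\pi$ be an irreducible essentially square-integrable representation of $G(F)$. Then there is a discrete $L$-parameter $\phi_\pi$, unique up to conjugacy, such that $\phi_\pi^{\mathrm{ss}}=\varphi_\pi$.
\end{thm}

There is no condition on $G$ or on $p$. The Langlands classification then gives a parameter for every representation.

\begin{cor}[Corollary \ref{cor:LLC}]
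 There is a canonical map $\pi\mapsto\phi_\pi$ from the irreducible smooth representations of $G(F)$ to the $L$-parameters relevant for $G$, such that $\phi_\pi^{\mathrm{ss}}=\varphi_\pi$. The representation $\pi$ is tempered (resp.\ essentially square-integrable) if and only if $\phi_\pi$ is bounded (resp.\ discrete).
\end{cor}

Theorem \ref{thm:intro} was known for groups where $\varphi_\pi$ has been compared with a correspondence constructed by other means: inner forms of $\GL_d$ (\cite{FS}, \cite{HKW}), $\mathrm{GSp}_4$, and unitary and orthogonal groups (\cite{Ham}, \cite{BMHN}, \cite{Pen}, \cite{DHKZ}). For tame $G$ with $p$ prime to the order of the Weyl group, Cotner and Feng \cite{CF} proved that $\varphi_\pi$ is itself discrete exactly for the non-singular supercuspidal representations. Over local function fields of characteristic greater than $3$, Gan, Harris and Sawin \cite{GHS} proved by global methods that the semisimple parameter of a discrete series representation comes from an essentially tempered $L$-parameter; their paper does not obtain discreteness. For a general $p$-adic group, even the existence of such a tempered parameter seems to be new. We make no claim here on the image or the fibers of $\pi\mapsto\phi_\pi$.

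The method also describes the action of the Weil group on the discrete series part of the cohomology. For a basic $b\in B(G)$, a representation $\rho$ of $G_b(F)$ and a representation $V$ of $\hG\rtimes W_E$, let $H_{b,V}[\rho]$ be the $\rho$-part of the cohomology of the corresponding spaces of local shtukas (see Section \ref{sec:FS}).

\begin{thm}[Theorem \ref{thm:Kottwitz}]
 Assume that $G$ is semisimple, $\pi$ is irreducible and square-integrable, and $\rho$ is irreducible. There is a virtual representation $\delta_{\pi,\rho}$ of the finite group $S_{\phi_\pi}$ such that, for every $V$,
 \[
  \sum_j(-1)^j\Ext^j_{G(F)}\bigl(\pi,H_{b,V}[\rho]\bigr)=\Hom_{S_{\phi_\pi}}(\delta_{\pi,\rho},V\circ\varphi_\pi)
 \]
 as virtual representations of $W_E$.
\end{thm}

This is the shape predicted by the Kottwitz conjecture (cf.\ \cite{HKW}). That conjecture also predicts the value of $\delta_{\pi,\rho}$, which we do not determine.

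Let us explain the proof for semisimple $G$. Put $\g=\Lie\hG$, let $A$ be the sheaf on $\Bun_G$ defined by $\pi$, and let $\chi_\pi(V)$ be the Euler characteristic of $R\Hom(A,T_VA)$, where $T_V$ is the Hecke operator. We estimate $\chi_\pi(\g^{\otimes n})$ in two ways. The Lefschetz trace formula shows that it grows like a positive multiple of $(\dim\g)^n$; the positivity comes from the formal degree of $\pi$. The second estimate rests on the following geometric result.

\begin{thm}[Theorem \ref{thm:connection}]
 For semisimple $G$, the category of sheaves on $\Bun_G$ has a connection over the stack of $L$-parameters, in the sense of Definition \ref{defn:connection}.
\end{thm}

Thus sheaves on $\Bun_G$ have Atiyah classes, as coherent sheaves on that stack do. The connection localizes $\chi_\pi(V)$ to the critical points of any invariant function $f$. For a suitable $f$, the only possible critical point above $\varphi_\pi$ is a bounded parameter $\phi$, so such a parameter exists. At this point the connection turns the local contribution into a Harish-Chandra bimodule for $\Lie S_\phi$. If $\dim S_\phi>0$, the multiplicities in such a bimodule grow too slowly to match the first estimate.

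Several ingredients have precedents. The idea of applying the formula of \cite{HKW} to large representations of $\hG$ is taken from Fu \cite{Fu}. The connection comes from a class of degree $2$ which is familiar from the derived Satake equivalence \cite{BF}. For algebraic curves, this class appears as the local Atiyah class in \cite[\S 2.3]{CW}, and commutator relations supported on the diagonal are proved in \cite{LW}, \cite{WW} and \cite{Wan}. The principle that derived Hecke operators see deformations of the parameter is found in \cite{Ven} and \cite{Ber}. The localization to critical points is modeled on the theory of matrix factorizations \cite{Eis}.

The paper is arranged as follows. Section 2 collects the results of \cite{FS} that we use. Section 3 contains the first estimate. In Section 4 we prove a commutation relation on the local Hecke stack, and in Section 5 we construct the connection from it. Section 6 carries out the localization. In Section 7 we obtain the second estimate and deduce the results above.

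\bigbreak
\noindent{\bfseries Notation}\quad
Let $q$ be the order of the residue field of $F$ and $\varpi$ a uniformizer. Fix an arithmetic Frobenius lift $\sigma\in W_F$, and let $\lvert\cdot\rvert$ be the unramified character with $\lvert\sigma\rvert=q$. Fix a prime $\ell\neq p$ and a surjection $t_\ell\colon I_F\to\Z_\ell$ from the inertia group. We put $\Lambda=\overline{\Q}_\ell$ and fix an isomorphism $\Lambda\cong\mathbb{C}$; this determines $\sqrt{q}\in\Lambda$.

We write $\LG=\hG\rtimes Q$, where $Q$ is a finite quotient of $W_F$. For an $L$-parameter $\phi$, its centralizer in $\hG$ is denoted by $S_\phi$. We call $\phi$ discrete if $S_\phi/Z(\hG)^Q$ is finite, and bounded if $\phi(W_F)$ is relatively compact in the complex topology. Derived categories are regarded as $\infty$-categories, and pull-backs, tensor products and fiber products of stacks are derived. In Sections 2--6, $G$ is semisimple and non-trivial, and $\g=\Lie\hG$.

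\section{Hecke operators and spectral action}\label{sec:FS}
Put $X=\mathrm{Div}^1$. It is proper and cohomologically smooth of dimension $1$ over $\overline{\mathbb{F}}_q$. Lisse sheaves on $X$ are representations of $W_F$, and the two have the same cohomology (\cite[\S II.1, \S IV.7]{FS}). The roots of unity of the untilt define a sheaf $\Lambda(1)$, which corresponds to the cyclotomic character. By local duality, the dualizing complex of $X$ is $\omega=\Lambda(1)[2]$. We put $\upsilon=\Lambda(-1)[-2]$. Geometric fibers are taken over $\Spd C\to X$, where $C$ is the completed algebraic closure of $F$.

For a finite set $J$, let $\Hck^J\to X^J$ be the local Hecke stack, and let $\cR^J$ be the category of algebraic representations of $(\LG)^J$. We omit $J$ if it has one element. We abbreviate ``universally locally acyclic'' to ULA.

\begin{thm}[{\cite[Theorem VI.0.2, \S\S VII.3--VII.5, \S IX.2]{FS}}]\label{thm:Satake}\leavevmode
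 \begin{enumerate}
  \item The exact category of flat perverse ULA $\Z_\ell[\sqrt{q}]$-sheaves on $\Hck^J$ is equivalent to that of representations of $(\hG\rtimes W_F)^J$ on finite projective modules. The underlying module is the cohomology of the geometric fiber of the affine Grassmannian, and the tensor product corresponds to the convolution $*$. The commutativity constraint is given by fusion.
  \item For solid sheaves, $g^*$ has a left adjoint $g_\natural$, which satisfies base change and the projection formula. The solid dual $K\mapsto K^\vee$ is a fully faithful contravariant functor on overconvergent \'etale complexes. It commutes with pull-back and with tensor products of complexes of finite Tor-dimension, and it turns proper push-forward $Rg_*$ into $g_\natural$. If $\mathbb{D}$ is the Verdier dual relative to $X^J$, then $K\mapsto\mathbb{D}(K)^\vee$ is a monoidal full embedding of the ULA complexes on $\Hck^J$ into the solid complexes.
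 \end{enumerate}
\end{thm}

Let $\cH^J$ be the category of solid $\Z_\ell[\sqrt{q}]$-complexes on $\Hck^J$, with its Hom complexes tensored with $\Lambda$, and idempotent completed. We view ULA complexes in $\cH^J$ through ii). We get $\Rep(Q^J)$-linear monoidal functors
\[
 \cR^J\longrightarrow\cH^J\longrightarrow\End\bigl(D_\blacksquare(\Bun_G\times X^J,\Lambda)\bigr),\qquad V\longmapsto\cS_V,\quad K\longmapsto T_K,
\]
which are functorial in $J$. We write $T_V$ for $T_{\cS_V}$. It induces an endofunctor of $D(\Bun_G)=D_{\mathrm{lis}}(\Bun_G,\Lambda)$ with an action of $W_F^J$. This functor preserves compact objects and ULA objects, and $T_{V^*}$ is its left and right adjoint.

For a basic $b\in B(G)$, let $i_b$ be the open immersion of the corresponding stratum. Sheaves on this stratum are complexes of smooth representations of $G_b(F)$. Let $V$ be a representation of $\hG\rtimes Q'$ for a subgroup $Q'\subset Q$ with preimage $W_E\subset W_F$. For $\rho$ irreducible, put
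\[
 H_{b,V}[\rho]=i_1^*T_Vi_{b*}\rho .
\]
It carries an action of $G(F)\times W_E$. By \cite[Proposition 6.4.5]{HKW}, if $V|_{\hG}$ is irreducible, it is the $\rho$-part of the cohomology of a tower of local shtuka spaces. Both $H_{b,V}[\rho]$ and $i_1^*T_Vi_{b!}\rho$ are bounded complexes with cohomology of finite length (\cite[Corollary I.7.3, \S VII.7, Theorem IX.2.2]{FS}).

Let $P$ be an open subgroup of the wild inertia group which is normal in $W_F$ and trivial in $Q$. Let $Z=\Spec R$ be the $\Lambda$-scheme of parameters $W_F/P\to\LG$, and put $\cX=[Z/\hG]$. Let $\Gamma\subset W_F/P$ be the discrete group generated by the wild inertia, $\sigma$, and a lift of a topological generator of the tame inertia. Let $\cC\subset D(\Bun_G)$ be generated under colimits by the compact objects $A$ such that $P^J$ acts trivially on all $T_VA$. It is a direct factor, and it contains any given compact object if $P$ is small (\cite[\S IX.5]{FS}).

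\begin{thm}[{\cite[\S\S VIII.1--VIII.3, \S X.1]{FS}}]\label{thm:spectral}\leavevmode
 \begin{enumerate}
  \item The scheme $Z$ is a local complete intersection of finite type and of dimension $\dim\hG$. The tangent complex of $\cX$ at $x$ is $R\Gamma(W_F,\Ad\circ x)[1]$. The $\Lambda$-points of $\Spec R^{\hG}$ are the conjugacy classes of semisimple parameters.
  \item The stack $\cX$ is the derived stack of maps $B\Gamma\to B(\LG)$ over $BQ$. The category $\QCoh(\cX)$ is the sifted colimit of the categories $\QCoh(B\hG^I)$, indexed by the finite sets $I$ with a map to $B\Gamma$.
  \item Through ii), the Hecke operators with their actions of $\Gamma^J$ define an action of $\QCoh(\cX)$ on $\cC$. The vector bundle attached to $V$, with its action of the Weil group, acts by $T_V$. If $\pi$ is irreducible and $i_{1!}\pi\in\cC$, then $R^{\hG}$ acts on $i_{1!}\pi$ by evaluation at $\varphi_\pi$.
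 \end{enumerate}
\end{thm}

Finally, for all reductive groups, the map $\pi\mapsto\varphi_\pi$ is compatible with central characters, with normalized parabolic induction, and with restriction along homomorphisms inducing an isomorphism of adjoint groups (\cite[Theorem I.9.6]{FS}).

\section{Lower bound from Lefschetz trace formula}
Let $\mathbf{c}$ be the set of conjugacy classes of strongly regular elliptic elements of $G(F)$. We give it the measure which appears in Weyl's integration formula when each elliptic torus has volume $1$. For representations $\pi_1$, $\pi_2$ of finite length, put $\EP(\pi_1,\pi_2)=\sum_j(-1)^j\dim\Ext^j(\pi_1,\pi_2)$. Their characters lie in $L^2(\mathbf{c})$, and by \cite[\S III.4]{SS} we have
\begin{equation}\label{eq:EP}
 \EP(\pi_1,\pi_2)=\int_{\mathbf{c}}\Theta_{\pi_1}(g^{-1})\Theta_{\pi_2}(g)\,dg.
\end{equation}
In particular $\EP$ is symmetric.

Let $g\in\mathbf{c}$ have centralizer $T$. The conjugacy classes in the stable class of $g$ form a torsor under the finite group
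\[
 \mathfrak{D}_T=\ker\bigl(X_*(T)_{W_F}\longrightarrow\pi_1(G)_{W_F}\bigr),
\]
which is generated by the images of the coroots. For $\lambda$ in the coroot lattice, we write $\lambda\cdot g$ for the translate of $g$. The form of the Lefschetz trace formula that we need is the following; see also \cite{Fu} and \cite{KV}.

\begin{prop}[{\cite[Theorem 6.5.2]{HKW}}]\label{prop:HKW}
 Let $V$ be a self-dual representation of $\hG/Z(\hG)$ and $\pi$ an irreducible representation of $G(F)$. The character of the virtual representation $H_{1,V}[\pi]$ at $g\in\mathbf{c}$ is
 \[
  \sum_{\lambda}\dim V[\lambda]\cdot\Theta_\pi(\lambda\cdot g),
 \]
 where $\lambda$ runs through the coroot lattice of $T$ and $V[\lambda]$ is the weight space.
\end{prop}

Let $\Theta_\pi^{\mathrm{st}}(g)$ be the average of $\Theta_\pi$ over the conjugacy classes in the stable class of $g$. Stable conjugation of tori preserves our measures. Hence $\Theta^{\mathrm{st}}_\pi$ is the orthogonal projection of $\Theta_\pi$ to the stable functions in $L^2(\mathbf{c})$.

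\begin{lem}\label{lem:stable}
 If $\pi$ is square-integrable, then $\Theta_\pi^{\mathrm{st}}\neq 0$.
\end{lem}

\begin{proof}
 Let $f_\pi$ be a pseudo-coefficient of $\pi$. Its integral over the conjugates of $g\in\mathbf{c}$ is $\overline{\Theta_\pi(g)}$ (\cite{Kaz}, \cite[\S III.4]{SS}). By the Plancherel formula, $f_\pi(1)$ is the formal degree of $\pi$, so it is non-zero.

 Take a regular elliptic $Y\in\Lie G(F)$ and apply Shalika's germ expansion to $f_\pi$. By the homogeneity of the germs, $\overline{\Theta_\pi^{\mathrm{st}}(\exp(\varpi^{2n}Y))}$ is a polynomial in $q^n$ for large $n$. Only the trivial unipotent class contributes to its constant term. By \cite{Rog}, the germ of that class is one and the same non-zero constant on all elliptic tori. So the polynomial is non-zero. The lemma follows, since $\Theta_\pi^{\mathrm{st}}$ is locally constant.
\end{proof}

Put $\chi_\pi(V)=\sum_j(-1)^j\dim\Ext^j(i_{1!}\pi,T_Vi_{1!}\pi)$.

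\begin{thm}\label{thm:lower}
 If $\pi$ is irreducible and square-integrable, then
 \[
  \lim_{n\to\infty}\frac{\chi_\pi(\g^{\otimes n})}{(\dim\g)^n}=\int_{\mathbf{c}}\lvert\Theta_\pi^{\mathrm{st}}(g)\rvert^2dg>0.
 \]
\end{thm}

\begin{proof}
 Put $V=\g^{\otimes n}$, which is self-dual. By adjunction and the symmetry of $\EP$,
 \[
  \chi_\pi(V)=\EP(\pi,i_1^*T_Vi_{1!}\pi)=\EP(i_1^*T_Vi_{1!}\pi,\pi)=\EP(\pi,H_{1,V}[\pi]).
 \]
 The weights of $\g$ define a probability measure on $\mathfrak{D}_T$. Its support contains $0$ and generates $\mathfrak{D}_T$, so its convolution powers tend to the uniform measure. By Proposition \ref{prop:HKW}, the character of $H_{1,V}[\pi]$ divided by $\dim V$ therefore tends to $\Theta_\pi^{\mathrm{st}}$ pointwise. It is dominated by the sum of $\lvert\Theta_\pi\rvert$ over the stable class, which lies in $L^2(\mathbf{c})$. As $\pi$ is unitary, \eqref{eq:EP} shows that the limit is $\int\overline{\Theta_\pi}\,\Theta_\pi^{\mathrm{st}}=\int\lvert\Theta_\pi^{\mathrm{st}}\rvert^2$. This is positive by Lemma \ref{lem:stable}.
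\end{proof}

\section{Commutation relation on the Hecke stack}\label{sec:commutation}
For a finite set $J$, put $J_+=\{0\}\sqcup J$. We work in $\cH^{J_+}$, and omit the functors induced by inclusions of finite sets from the notation. The complexes $\Lambda(1)$, $\omega$ and $\upsilon$ are always pulled back from the factor $X$ with index $0$, and $\upsilon$ also denotes the corresponding twist of the unit object. For $U\in\cR$, we write $U_j$ for its pull-back to the $j$th factor. We call $U$ \emph{reduced} if $Z(\hG)$ acts trivially on it and $U^{\hG}=0$. For example, $\g^*$ is reduced.

We will use the following parity property. If $Z(\hG)$ acts trivially on $V\in\cR$, then the $*$- and $!$-restrictions of $\cS_V$ to the Schubert cells are lisse, geometrically constant, and concentrated in even degrees. Indeed, \cite[\S VI.6]{FS} reduces this to the parity of intersection complexes on the Witt vector Grassmannian, for which see \cite[proof of Lemma 2.1]{Zhu}. Moreover, the geometric fibers of the Schubert cells, and of their images in $\Hck$, have only even cohomology; it is that of a flag variety and of the classifying stack of a Levi subgroup, respectively.

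\begin{lem}\label{lem:vanishing}
 Let $U\in\cR$ be reduced.
 \begin{enumerate}
  \item Let $e$ be the unit section of the affine Grassmannian. Then $e^!\cS_U$ lies in degrees $\ge 2$, and $\mathrm{H}^2(e^!\cS_U)$ is a semisimple representation of $W_F$.
  \item For $V,V'\in\cR^J$ and $j<0$, we have $\Ext^j(\upsilon\otimes\cS_V,\cS_{U_0\otimes V'})=0$.
 \end{enumerate}
\end{lem}

\begin{proof}
 Let us prove i). The cohomology of $e^!\cS_U$ vanishes in negative degrees by perversity, in degree $0$ because $U^{\hG}=0$, and in degree $1$ by parity. Again by parity, the spectral sequence computing the cohomology of $\cS_U$ on the geometric Grassmannian from the $!$-restrictions to the cells degenerates. Hence $\mathrm{H}^2(e^!\cS_U)$ embeds into this cohomology. By Theorem \ref{thm:Satake} i), a subgroup of finite index of $W_F$ acts on the latter by a sum of powers of $\lvert\cdot\rvert^{1/2}$. This gives the semisimplicity.

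 The group in ii) is $\Ext^{j+2}(\cS_V,\cS_{U_0\otimes V'}(1))$. It vanishes for $j+2<0$ by perversity. For $j+2=0,1$ it can be computed in the exact category of Theorem \ref{thm:Satake} i), which is stable under extensions. The $0$th copy of $\hG$ acts trivially on the first representation and has no invariants in the second. So there are no non-zero morphisms, and every extension splits after inverting $\ell$.
\end{proof}

Let $\Delta\colon X\to X^{\{0,1\}}$ be the diagonal, and write $p$ for any projection which forgets the factor with index $0$. Dualizing the Gysin map $\Delta_*\Lambda\to\omega$ and the trace map $Rp_*\omega\to\Lambda$ by Theorem \ref{thm:Satake} ii), we get
\begin{equation}\label{eq:gamma}
 \gamma\colon\upsilon\longrightarrow\Delta_\natural\Lambda,\qquad\eta\colon\Lambda\longrightarrow p_\natural\upsilon,\qquad p_\natural(\gamma)\circ\eta=\mathrm{id}.
\end{equation}
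For $j\in J$, let $\Delta_j\colon X^J\to X^{J_+}$ be the locus $x_0=x_j$. The functoriality for the map $J_+\to J$ sending $0$ to $j$ identifies $\Delta_j^*\cS_{U_j}$ with $\Delta_j^*\cS_{U_0}$. So we can define
\[
 \tau_j\colon\upsilon\otimes\cS_{U_j}\xrightarrow{\ \gamma\ }\Delta_{j\natural}\Delta_j^*\cS_{U_j}=\Delta_{j\natural}\Delta_j^*\cS_{U_0}\longrightarrow\cS_{U_0}.
\]
The convolution of $\tau_j$ with the identity of any $\cS_{V'}$ is also denoted by $\tau_j$.

\begin{lem}\label{lem:Gysin}
 Let $J=\{1\}$, let $U$ be reduced, and let $V,V'\in\cR^J$. Then $D\mapsto\tau_1\circ D$ is a bijection from $\Hom_{\LG}(V,U\otimes V')$ onto the set of morphisms $\upsilon\otimes\cS_V\to\cS_{U_0\otimes V'}$ which vanish outside the diagonal.
\end{lem}

\begin{proof}
 Let $K$ and $K'$ be the Verdier duals of the \'etale sheaves $\cS_V$ and $\cS_{U_0\otimes V'}$. By Theorem \ref{thm:Satake} ii), the morphisms in question correspond to morphisms $K'\to K\otimes\omega$. Let $\jmath$ be the inclusion of the complement of the diagonal. Since $K$ is ULA, tensoring with $K$ commutes with $R\jmath_*$ on complexes coming from the base (\cite[Proposition IV.2.19]{FS}). Hence we have a distinguished triangle
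 \[
  \Delta_*\Delta^*K\longrightarrow K\otimes\omega\longrightarrow R\jmath_*\jmath^*(K\otimes\omega).
 \]
 Apply $\Hom(K',-)$. The first term gives $\Hom_{\LG}(V,U\otimes V')$, and the first map gives $D\mapsto\tau_1\circ D$. This proves the surjectivity.

 For the injectivity, we need the vanishing of $\Ext^1(\cS_V,\cS_{U_0\otimes V'}(1))$ outside the diagonal. There the Hecke stack is a product of two Hecke stacks with one leg, and this group is $\Ext^1(\Lambda\boxtimes\cS_V,e^!\cS_U(1)\boxtimes\cS_{V'})$. It vanishes by Lemma \ref{lem:vanishing} i) and perversity.
\end{proof}

For a morphism $B\colon\upsilon\to\cS_U$ in $\cH^{\{0\}}$ and $V\in\cR^J$, put
\[
 [B,V]=B*\mathrm{id}_{\cS_V}-\mathrm{id}_{\cS_V}*B\colon\ \upsilon\otimes\cS_V\longrightarrow\cS_{U_0\otimes V}.
\]
Let $a_{V,j}\colon V\to\g^*_j\otimes V$ be the map given by the action of the $j$th copy of $\g$.

\begin{thm}\label{thm:commutation}
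 There exists $B\colon\upsilon\to\cS_{\g^*}$ such that, for every $J$ and every $V\in\cR^J$,
 \[
  [B,V]=\sum_{j\in J}\tau_j\circ a_{V,j}.
 \]
\end{thm}

The main point is that some commutator is non-zero. Write $\g=\bigoplus_a\g_a$, where $a$ runs through the $F$-simple factors of $G_{\mathrm{ad}}$. The $\g_a$ are irreducible and pairwise non-isomorphic representations of $\LG$.

\begin{lem}\label{lem:nonzero}
 For each $a$, there exist a reduced $U$, a morphism $B\colon\upsilon\to\cS_U$, and $V\in\cR^{\{1\}}$ on which $\g$ acts through $\g_a$, such that $[B,V]\neq0$.
\end{lem}

\begin{proof}
 We will only use representations which are trivial on $Z(\hG)$. The corresponding sheaves are pulled back from the Hecke stack of $G_{\mathrm{ad}}$. On their supports the map of Hecke stacks is a gerbe under a finite group, so this pull-back is fully faithful; it also commutes with convolution. Furthermore $G_{\mathrm{ad}}$ and its quasi-split inner form have the same classifying stack over $F$, and hence the same Hecke stacks. So we may assume that $G$ is adjoint and quasi-split.

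 Fix a Borel pair over $F$. Let $\lambda$ be the sum of all positive coroots, and $\mu$ the sum of those in the factor $a$. Both are defined over $F$. The irreducible representations $V_\lambda$ and $V_\mu$ of $\hG$ extend to $\LG$. Take $V=V_\mu$, and let $U$ be the space of endomorphisms of $V_\lambda$ with trace zero.

 Let $\Hck_\lambda\subset\Hck^{\{0\}}$ be the stratum of modifications of type $\lambda$. As $\lambda$ is regular, such a modification defines a Borel reduction of the first bundle on the untilt $x_0$. Let $\mathcal{L}$ be the line bundle attached to this reduction and to the sum $2\rho_G$ of the positive roots. The Kummer sequence gives $c_1(\mathcal{L})\in H^2(\Hck_\lambda,\Lambda(1))$.

 On geometric fibers, consider the restriction map
 \[
  \Ext^2_C(\cS_{V_\lambda},\cS_{V_\lambda}(1))\longrightarrow H^2(\Hck_{\lambda,C},\Lambda(1)).
 \]
 It is surjective, since the $\Ext^3$ between the $*$- and $!$-restrictions to the boundary vanishes by parity. The classifying stack of the semisimple group $G_C$ has no $H^2$. Hence, by duality and Lemma \ref{lem:vanishing} i), the source is the semisimple representation $\mathrm{H}^2(e^!\cS_U)(1)$ of $W_F$, whose invariants are $\Hom(\upsilon,\cS_U)$. We can therefore choose $B\colon\upsilon\to\cS_U$ such that the composite
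 \[
  c\colon\upsilon\otimes\cS_{V_\lambda}\xrightarrow{B*\mathrm{id}}\cS_{U\otimes V_\lambda}\longrightarrow\cS_{V_\lambda}
 \]
 restricts to $c_1(\mathcal{L})$ on $\Hck_{\lambda,C}$. This geometric fiber is connected and has no $H^1$. So the restriction of $c$ to $\Hck_\lambda$ is $c_1(\mathcal{L})+c'$ for some $c'\in H^2(X,\Lambda(1))$.

 Suppose that $[B,V_\mu]=0$. Then $c*\mathrm{id}=\mathrm{id}*c$ on $\cS_{V_\lambda\boxtimes V_\mu}$. Fix $x_1\in X(C)$ and let $x_0$ vary. For a divisor $\mathfrak{d}$ on the Fargues-Fontaine curve with coefficients in the $F$-rational cocharacters, let $\cE(\mathfrak{d})$ be the associated $G$-bundle. The modification $\cE(0)\dashrightarrow\cE(\lambda x_0+\mu x_1)$ defines a map
 \[
  s\colon X\times\Spd C\longrightarrow\Hck^{\{0,1\}}.
 \]
 Over $s$, each of the two bounded convolution maps is an isomorphism. Indeed they are proper, and their geometric fibers are single points; on the diagonal this holds because $\lambda+\mu$ is the largest possible type. The intermediate bundles are $\cE(\lambda x_0)$ and $\cE(\mu x_1)$, respectively.

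 Thus $s^*\cS_{V_\lambda\boxtimes V_\mu}$ is invertible, and $s^*(c*\mathrm{id})$ and $s^*(\mathrm{id}*c)$ are classes in $H^2(X\times\Spd C,\Lambda(1))$. They are the pull-backs of $c_1(\mathcal{L})+c'$ by the modifications
 \[
  \cE(0)\dashrightarrow\cE(\lambda x_0)\quad\text{and}\quad\cE(\mu x_1)\dashrightarrow\cE(\lambda x_0+\mu x_1).
 \]
 Since $\cO(x_1)\cong\cO(1)$, their difference is $\pm\langle2\rho_G,\mu\rangle\,c_1(\cO(1)|_{x_0})$.

 The line bundle $\cO(1)|_{x_0}$ on $X$ is trivial on the $\Z$-cover $\Spd\breve{F}$, with descent datum $\varpi^{\pm1}$. Up to sign, its Chern class in $H^2(W_F,\Lambda(1))$ is therefore the cup product of $W_F\to\Z$ with the Kummer class of $\varpi$. This is non-zero by local class field theory. It remains non-zero on $X\times\Spd C$ by \cite[Theorem 19.5]{Sch}. As $\langle2\rho_G,\mu\rangle>0$, we have a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:commutation}]
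 Both sides are additive in $V$ and satisfy the Leibniz rule for tensor products. Every object of $\cR^J$ is a sum of external products, so we may assume $J=\{1\}$.

 Let $U$ be reduced and $B\colon\upsilon\to\cS_U$ arbitrary. Outside the diagonal, the convolution in either order is the external product. Hence $[B,V]$ vanishes there. By Lemma \ref{lem:Gysin}, $[B,V]=\tau_1\circ D_V$ for a unique $D_V\colon V\to U\otimes V$. By the uniqueness, $D_V$ is natural in $V$ and satisfies $D_{V\otimes V'}=D_V\otimes1+1\otimes D_{V'}$. By Tannaka duality, there is a unique $d(B)\in\Hom_{\LG}(\g^*,U)$ such that $D_V=(d(B)\otimes1)\circ a_{V,1}$ for all $V$.

 The map $B\mapsto d(B)$ is linear, and natural in $U$. For $U=\g^*$, its image is thus an ideal of $\End_{\LG}(\g^*)=\prod_a\Lambda$. Lemma \ref{lem:nonzero} gives $U$ and $B$ such that $d(B)$ is non-zero on $\g_a^*$. Composing $B$ with a suitable map $U\to\g^*$, we see that the ideal has non-zero $a$-component. As this holds for every $a$, the ideal contains the identity.
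\end{proof}

\section{Connection over the stack of $L$-parameters}
Let $\cY$ be the quotient of a derived affine $\Lambda$-scheme by a reductive group, with perfect cotangent complex $\mathbb{L}_\cY$. The complex $M=M_\cY=\mathbb{L}_\cY[1]$ is connective. Let $r\colon\cY[M]\to\cY$ be the projection from the split square-zero extension. The space of retractions $\cY[M]\to\cY$ is $\Map(\mathbb{L}_\cY,M)$. Its loop space at $r$ is $\Map(M,M)$, so the identity of $M$ gives a tautological automorphism $\alpha$ of $r$. For $K\in\QCoh(\cY)$, it acts on $r^*K=K\oplus(M\otimes K)$ by $1+\at_K$, where
\[
 \at_K\colon K\longrightarrow M\otimes K
\]
is the Atiyah class. It is compatible with pull-back. If $\cY=BH$, then $M=\h^*$ and $\at_K$ is the action of $\h=\Lie H$.

Let $\cD$ be a presentable $\QCoh(\cY)$-module. Then $\alpha$ induces an autoequivalence $\alpha_\cD$ of the base change of $\cD$ to $\cY[M]$. Put $\cJ=\cJ_\cY=r_*\alpha_\cD r^*$. We have a fiber sequence of $\QCoh(\cY)$-linear endofunctors of $\cD$
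\[
 M\otimes-\longrightarrow\cJ\longrightarrow\mathrm{id}.
\]
Concretely, $\cJ$ is the functor $\mathrm{id}\oplus(M\otimes-)$, with its commutation with $K\otimes-$ twisted by $1+\at_K$.

\begin{defn}\label{defn:connection}
 A \emph{connection} on $\cD$ is a $\QCoh(\cY)$-linear section of $\cJ\to\mathrm{id}$.
\end{defn}

The second component of a connection is a natural morphism $\theta_A\colon A\to M\otimes A$. We fix the sign in the definition of $\alpha_\cD$ so that the linearity reads
\begin{equation}\label{eq:Leibniz}
 \theta_{K\otimes A}=\at_K\otimes1+1\otimes\theta_A .
\end{equation}
A connection also contains the higher compatibilities of this rule, which are needed for base change.

For $g\colon\cY'\to\cY$, the tautological automorphisms agree under $\cY'[M_{\cY'}]\to\cY[M_\cY]$. This has two consequences.
\begin{itemize}
 \item[(a)] On a $\QCoh(\cY')$-module, $\cJ_{\cY'}$ is, as a $\QCoh(\cY)$-linear functor, the push-out of $\cJ_\cY$ along $g^*M_\cY\to M_{\cY'}$.
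 \item[(b)] On the base change $\cD'$ of a $\QCoh(\cY)$-module $\cD$, the functor $\cJ_{\cY'}$ is the push-out of the base change of $\cJ_\cY$ along the same map. So a connection on $\cD$ induces one on $\cD'$.
\end{itemize}

\begin{lem}\label{lem:connection}
 Let $\cD$ have a connection.
 \begin{enumerate}
  \item For $A\in\cD$, let $\cA=\underline{\End}(A)$ be its endomorphism algebra in $\QCoh(\cY)$, and regard $\theta_A$ as an element of $H^0(\cY,M\otimes\cA)$. Then $\at_\cA$ is the commutator with $\theta_A$.
  \item Let $\iota\colon\cY_0\to\cY$ be the derived zero locus of a function $f$, and $\cD_0$ the base change of $\cD$, with the induced connection. Consider the triangle
  \[
   M_{\cY_0}\xrightarrow{\ \partial\ }\cO[2]\xrightarrow{\ df\ }\iota^*\mathbb{L}_\cY[2],
  \]
  and put $u=\partial\circ\theta\colon\mathrm{id}_{\cD_0}\to\mathrm{id}_{\cD_0}[2]$. Then $u$ is $\QCoh(\cY)$-linear, and its fiber is the counit $\iota^*\iota_*\to\mathrm{id}$.
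 \end{enumerate}
\end{lem}

\begin{proof}
 For i), apply the naturality of $\theta$ to the evaluation map $\cA\otimes A\to A$, and expand $\theta_{\cA\otimes A}$ by \eqref{eq:Leibniz}.

 Let us prove ii). Note that $\cO[2]=\mathbb{L}_{\cY_0/\cY}[1]$. The composite $\cY_0[\cO[2]]\to\cY_0[M_{\cY_0}]\to\cY[M_\cY]$ factors through the zero section, on which a connection is the identity by definition. Hence $u$ does not depend on the connection: $1+u$ is the automorphism of the pull-back functor to $\cY_0[\cO[2]]$ induced by the tautological automorphism $\alpha$ of the $\cY$-morphism $\cY_0[\cO[2]]\to\cY_0$. In particular $u$ is $\QCoh(\cY)$-linear.

 The first projection identifies $\cY_0\times_\cY\cY_0$ with $\cY_0[\cO[1]]$. The second projection is then the retraction given by the identity of $\mathbb{L}_{\cY_0/\cY}$. Since $\cO\oplus\cO[1]=\cO\times_{\cO\oplus\cO[2]}\cO$, this retraction is obtained by gluing two identity maps along $\alpha$. Therefore $\iota^*\iota_*A=\mathrm{pr}_{1*}\mathrm{pr}_2^*A$ is the fiber product of the maps $(1,0)$ and $(1,u)$ from $A$ to $A\oplus A[2]$. This is the fiber of $u$.
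\end{proof}

We return to the notation of Section \ref{sec:FS}.

\begin{thm}\label{thm:connection}
 The $\QCoh(\cX)$-module $\cC$ has a connection.
\end{thm}

By Theorem \ref{thm:spectral} ii), $\cX$ is a limit of copies of $B\hG$ indexed by $B\Gamma$. Hence $M=M_\cX$ is the $\Gamma$-homology of the bundle $\g^*$, and $M\otimes A=\colim_{B\Gamma}T_{\g^*}A$. We first express this functor geometrically.

\begin{lem}\label{lem:homology}
 For $A\in\cC$, the natural map $M\otimes A\to p_\natural T_{\g^*}p^*A$ is an isomorphism.
\end{lem}

\begin{proof}
 We may assume that $A$ is compact. Put $A'=T_{\g^*}A$. The pull-back from $\Bun_G\times BW_F$ to $\Bun_G\times X$ is fully faithful (\cite[\S IX.1]{FS}), so the target is the solid homology of $W_F/P$ with coefficients in $A'$.

 Since $A'$ is compact, the image of the inertia group in its automorphism group is an $\ell$-adic Lie group (cf.\ \cite[proof of Proposition IX.5.1]{FS}). So there is an open subgroup $I'\subset I_F/P$, normal in $W_F/P$, which embeds into the tame inertia and acts on $A'$ through its quotient $\Z_\ell$. We have $\Gamma\cap I'\cong\Z[1/p]$ and $\Gamma/(\Gamma\cap I')=(W_F/P)/I'$. It thus suffices to compare the homology of $\Z[1/p]$ with that of $\Z_\ell$. The group $\Z[1/p]$ is an increasing union of cyclic groups $\langle w\rangle$, each dense in $\Z_\ell$. The homology of $\langle w\rangle$ and the solid homology of $\Z_\ell$ are both the cone of $w-1$.
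\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:connection}]
 We lift the extension $\cJ$ to the Hecke stacks, where all higher compatibilities are automatic.

 \emph{Step 1: description of $\cJ$.} Let $\cE$ be an $\cR^I$-bimodule category over $\Rep(Q^I)$. Write $\cZ_I(\cE)$ for the category of objects $z\in\cE$ with coherent $\Rep(Q^I)$-linear isomorphisms $V*z\cong z*V$ for $V\in\cR^I$. It is the limit of the Hochschild cosimplicial category, whose $n$th term consists of the multilinear functors from $(\cR^I)^n$ to $\cE$.

 By Theorem \ref{thm:spectral} ii), a $\QCoh(\cX)$-linear structure on a functor is a compatible family of $\QCoh(B\hG^I)$-linear structures, indexed by the maps $I\to B\Gamma$. We index this limit by the twisted arrows $I\to J\to B\Gamma$, and take the limit over $B\Gamma^J$ first. This gives
 \begin{equation}\label{eq:limit}
  \End_{\QCoh(\cX)}(\cC)=\lim_{I\to J}\cZ_I\bigl(\End(\cC)^{B\Gamma^J}\bigr),
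 \end{equation}
 where the terms are contravariant in $I$ and covariant in $J$.

 Let $L_J\in\cZ_J(\cR^J)$ be the representation $\Lambda\oplus\bigoplus_{j\in J}\g_j^*$, with its commutation with $V$ twisted by $1+\sum_ja_{V,j}$. It represents $\cJ$ for $B\hG^J$. It is an extension of $\Lambda$ by $\bigoplus_j\g_j^*$, and is covariant in $J$. By (a) above, the component of $\cJ_\cX$ at $I\to J$ in \eqref{eq:limit} is the push-out of $T_{L_J}$ along the sum of the canonical maps
 \begin{equation}\label{eq:canonical}
  T_{\g_j^*}\longrightarrow\colim_{B\Gamma}T_{\g_0^*}=M\otimes-.
 \end{equation}

 \emph{Step 2: lifting to the Hecke stacks.} Put $\cZ=\lim_{I\to J}\cZ_I(\cH^{J_+})$. Both $\upsilon$ and $\cS_{\g_0^*}$ define objects of $\cZ$: the first comes from the base, and the second from the symmetric monoidal category $\cR^{J_+}$. The morphism $\tau_j$ is built from $\gamma$, which is a morphism on the base, and from the functoriality of $V\mapsto\cS_V$ for $J_+\to J$. Hence it is a morphism in $\cZ_J(\cH^{J_+})$, functorial in the pointed set $(J,j)$. Summing over $j$, we get a morphism
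 \[
  \bigoplus_{j\in J}\upsilon\otimes\cS_{\g_j^*}\longrightarrow\cS_{\g_0^*}
 \]
 which is functorial in $J$. Let $\cK_J$ be the push-out of $\upsilon\otimes\cS_{L_J}$ along it. It is an extension of $\upsilon$ by $\cS_{\g_0^*}$. The transition maps between the $\cK_J$ are isomorphisms, since they are so on the two ends. We obtain a fiber sequence in $\cZ$
 \begin{equation}\label{eq:K}
  \cS_{\g_0^*}\longrightarrow\cK\longrightarrow\upsilon.
 \end{equation}

 For $K\in\cH^{J_+}$, put $\Pi(K)=p_\natural T_Kp^*$. By base change and the projection formula, $\Pi$ is a functor of $\cR^J$-bimodules, compatible with maps $J\to J'$. We have $\Pi(\upsilon)=p_\natural\upsilon\otimes-$, and $\Pi(\cS_{\g_0^*})=M\otimes-$ on $\cC$ by Lemma \ref{lem:homology}. Thus $\Pi$ takes \eqref{eq:K} to a fiber sequence in \eqref{eq:limit}. By \eqref{eq:gamma}, $\Pi(\tau_j)\circ\eta$ is the map $p_\natural\Delta_{j\natural}\Delta_j^*T_{\g_0^*}p^*\to p_\natural T_{\g_0^*}p^*$, which is \eqref{eq:canonical}. By Step 1, $\cJ_\cX$ is therefore the pull-back of $\Pi(\cK)$ along $\eta\colon\mathrm{id}\to\Pi(\upsilon)$. It remains to split \eqref{eq:K}.

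 \emph{Step 3: the splitting.} By Lemma \ref{lem:vanishing} ii), all the spaces $\Map(\upsilon\otimes\cS_V,\cS_{\g_0^*\otimes V'})$ are discrete. So are the spaces of natural transformations formed from them. Hence, in each cosimplicial degree and for each $I\to J$, the sections of $\cK\to\upsilon$ form a discrete space. The space of sections in $\cZ$ is thus an ordinary limit of sets, in which only the cosimplicial degrees $0$ and $1$ matter.

 Use the decomposition $L_J=\Lambda\oplus\bigoplus_j\g_j^*$ of the underlying representation. A section in $\cZ$ is then a compatible family of homotopy classes $B_J\colon\upsilon\to\cS_{\g_0^*}$ in $\cH^{J_+}$ such that $[B_J,V]=\epsilon\sum_j\tau_j\circ a_{V,j}$ for all $V\in\cR^J$. Here $\epsilon$ is a fixed sign, which depends on the convention for the order of convolution. If $B$ is as in Theorem \ref{thm:commutation}, the images of $\epsilon B$ form such a family.
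\end{proof}

\section{Localization to one orbit}\label{sec:localization}
Fix an irreducible representation $\pi$ of $G(F)$, choose $P$ so that $A=i_{1!}\pi$ lies in $\cC$, and put $\varphi=\varphi_\pi$. Let $Z_\varphi$ be the fiber of $Z\to\Spec R^{\hG}$ through $\varphi$. Let $S$ be the centralizer of $\varphi$, with Lie algebra $\s$, and put
\[
 \g_\pm=\{v\in\g\mid\Ad\varphi(w)v=\lvert w\rvert^{\pm1}v\text{ for all }w\in W_F\}.
\]
For $a\in S$ and $N\in\g_+$ with $\Ad(a)N=N$, define a point $x(a,N)$ of $Z$ by
\[
 x(a,N)(\sigma^nw)=a^n\varphi(\sigma^nw)\exp(t_\ell(w)N)\qquad(n\in\Z,\ w\in I_F).
\]
By Grothendieck's monodromy theorem and the Jordan decomposition, every $\Lambda$-point of $Z_\varphi$ is conjugate to some $x(e^t,N)$, where $t\in\s$ is nilpotent and $[t,N]=0$.

Choose $m\ge1$ such that the semisimple automorphism $g_0=\Ad\varphi(\sigma^m)$ of $\g$ commutes with $\Ad\varphi(W_F)$. For an eigenvalue $\beta$ of $g_0$, put $c_\beta=2\log\lvert\beta\rvert/(m\log q)$. The operator which is $c_\beta$ on the $\beta$-eigenspace is a derivation of $\g$, so it equals $\ad h$ for a unique $h\in\g$. The element $h$ lies in $\s$ and is fixed by $S$, and $\ad h=\pm2$ on $\g_\pm$.

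Suppose that $N\in\g_+$ satisfies $h=[N,N^-]$ for some $N^-\in\g_-$. Then $(N,h,N^-)$ is an $\mathfrak{sl}_2$-triple, possibly zero. Let $\xi\colon\SL_2\to\hG$ be the associated homomorphism. The formula
\begin{equation}\label{eq:phi}
 \phi(w,y)=\varphi(w)\xi(d_w)^{-1}\xi(y)
\end{equation}
defines an $L$-parameter with $\phi^{\mathrm{ss}}=\varphi$. It is bounded by the definition of $h$. Let $O\subset Z_\varphi$ be the union of the $\hG$-orbits of the points $x(1,N)$ for all such $N$. At this stage $O$ might be empty.

\begin{lem}\label{lem:critical}\leavevmode
 \begin{enumerate}
  \item If $O$ is not empty, it is a single orbit, its stabilizer is the reductive group $S_\phi$, and $Z$ is smooth along $O$.
  \item There exists $f\in R^{\hG}$ such that $f(\varphi)=0$, and $df$ is non-zero in the fiber of $\Omega^1_Z$ at every point of $Z_\varphi\setminus O$.
 \end{enumerate}
\end{lem}

\begin{proof}
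 Let $N$ be as above. By the representation theory of $\mathfrak{sl}_2$, the map $\ad N\colon\s\to\g_+$ is surjective and $\ad N\colon\g_-\to\s$ is injective. The first fact shows that $N$ lies in the unique open $S$-orbit of $\g_+$. The second shows, by local duality, that $H^2(W_F,\Ad\circ x(1,N))=0$, which gives the smoothness. An element of $\hG$ fixing $x(1,N)$ fixes $\varphi$ and $N$, hence also $h$ and $N^-$. So the stabilizer is $S_\phi$. This proves i).

 For ii), choose by interpolation a polynomial $\Phi$ such that
 \[
  z\Phi'(z)\equiv c_\beta+\log(z/\beta)\pmod{(z-\beta)^{\dim\g}}
 \]
 for each eigenvalue $\beta$ of $g_0$. Put $f(x)=\Tr\Phi(\Ad x(\sigma^m))$, and adjust the constant term of $\Phi$ so that $f(\varphi)=0$. The set of points of $Z_\varphi$ where $df$ vanishes is constructible. So it suffices to show that a point $x=x(e^t,N)$ in this set lies in $O$.

 Let $\langle\ ,\ \rangle$ be the Killing form of $\g$, and $\s^N$ the centralizer of $N$ in $\s$. For $v\in\s^N$, the point $x((1+\varepsilon v)e^t,N)$ is a tangent vector at $x$. Put $Y=\Ad x(\sigma^m)=e^{m\ad t}g_0$; then $Y\Phi'(Y)=\ad(h+mt)$. Hence the derivative of $f$ along this vector is
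 \[
  \Bigl\langle\sum_{j=0}^{m-1}e^{j\ad t}v,\ h+mt\Bigr\rangle=m\langle v,h+mt\rangle.
 \]
 It follows that $h+mt$ is orthogonal to $\s^N$.

 By the graded Jacobson-Morozov theorem (\cite[\S 2]{GR}), there is an $\mathfrak{sl}_2$-triple $(N,h',N^-)$ with $h'\in\s$ and $N^-\in\g_-$. The element $h'=[N,N^-]$ is orthogonal to $\s^N$, which contains $t$ and $v=h-h'$. Also $\langle h,t\rangle=0$, because $t$ is nilpotent and commutes with $h$. Therefore
 \[
  0=\langle v,h+mt\rangle=\langle v,v\rangle.
 \]
 Since $h$ and $h'$ commute, $\ad v$ is semisimple with real eigenvalues. Hence $v=0$, that is, $h=h'$.

 Now $\s^N$ is the space of invariants of the semisimple representation $\Ad\circ\phi$, so the Killing form is non-degenerate on it. Both $h$ and $h+mt$ are orthogonal to $\s^N$, and $t\in\s^N$. Thus $t=0$ and $x\in O$.
\end{proof}

Let $\iota\colon\cX_0\to\cX$ be the derived zero locus of $f$, and $\cC_0$ the base change of $\cC$. By Theorem \ref{thm:connection} and Lemma \ref{lem:connection}, we have a connection $\theta$ and an operator $u$ on $\cC_0$.

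Let $A'$ be either $A$ or $i_{b*}\rho$, with $b$ basic and $\rho$ irreducible. In the second case we take $P$ so small that $i_{b!}\rho\in\cC$. Then $A'\in\cC$, since $A'$ is indecomposable and receives a non-zero map from $i_{b!}\rho$. The algebra $R\End(A')$ has no negative cohomology, and its $H^0$ is $\Lambda$. We assume that $R^{\hG}$ acts on $A'$ by evaluation at $\varphi$, as it does on $A$. Truncation then gives a map of algebras $\Lambda[f]/(f)\to R\End(A')$ over the polynomial ring $\Lambda[f]$. In other words, $A'=\iota_*A'_0$ for an object $A'_0\in\cC_0$. In particular $A=\iota_*A_0$.

We define objects of $\QCoh(\cX)$ by
\[
 \cA'=\iota_*\underline{\Hom}(A_0,A_0'),\qquad\cB'=\colim\bigl(\cA'\xrightarrow{\ u\ }\cA'[2]\xrightarrow{\ u\ }\cA'[4]\longrightarrow\cdots\bigr),
\]
where $u$ acts through $A_0$. If $A'=A$, we write $\cA$ and $\cB$ for them. Then $\cA=\iota_*\cA_0$ for the algebra $\cA_0=\underline{\End}(A_0)$, and $\cB$ is a left $\cA$-module.

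\begin{prop}\label{prop:localization}\leavevmode
 \begin{enumerate}
  \item For every $V$, the spaces $H^j(\cX,V\otimes\cB')$ are finite-dimensional, and
  \[
   H^0(\cX,V\otimes\cB')-H^1(\cX,V\otimes\cB')=\sum_j(-1)^j\Ext^j(A,T_VA')
  \]
  as virtual representations of $W_E$.
  \item The fiber of $\cB'$ at every point of $Z\setminus O$ is zero.
  \item Assume that $O\neq\emptyset$. Put $H=S_\phi$, and let $x\colon BH=[O/\hG]\to\cX$ be the inclusion. Then $D^\bullet=H^\bullet(x^*\cB)$ is a graded algebra with an algebraic action of $H$. There is an $H$-equivariant homomorphism of Lie algebras $\nu\colon\h\to D^0$ such that each $v\in\h$ acts on $D^\bullet$ by the commutator with $\nu(v)$.
 \end{enumerate}
\end{prop}

\begin{proof}
 Let us prove i). Put $C_V=R\Gamma(\cX,V\otimes\cA')=R\Hom(A_0,V\otimes A'_0)$. Lemma \ref{lem:connection} ii) gives a $W_E$-equivariant triangle
 \begin{equation}\label{eq:triangle}
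  C_V[-2]\xrightarrow{\ u\ }C_V\longrightarrow R\Hom(A,T_VA').
 \end{equation}
 The total cohomology of the last term is finite-dimensional. The counit $\iota^*\iota_*\to\mathrm{id}$ splits after applying $\iota_*$, so $\iota_*u=0$. Since $\iota_*$ is conservative and commutes with colimits, the colimit of $A_0\to A_0[2]\to\cdots$ is zero. Therefore $C_V$ is the limit of the cones of the maps $u^n\colon C_V[-2n]\to C_V$. It follows that $C_V$ has the same lower cohomological bound as $R\Hom(A,T_VA')$.

 The long exact sequence of \eqref{eq:triangle} now shows that each $H^j(C_V)$ is finite-dimensional, and that $u$ is bijective in large degrees. Thus $H^j(\cX,V\otimes\cB')=H^{j+2n}(C_V)$ for large $n$. The alternating sum of the same sequence, up to degree $2n+1$, gives the formula.

 Next consider ii). Take $V$ trivial and $A'=A$ in \eqref{eq:triangle}. We see that $H^0(\cX,\cA)$ embeds into $\End(A)=\Lambda$. So $R^{\hG}$ acts on the unit of $\cA$ by evaluation at $\varphi$, and the fibers of $\cA$ outside $Z_\varphi$ are zero rings. Since $\cA'$ is a right $\cA$-module, the fibers of $\cA'$ and $\cB'$ vanish there.

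 Let $y$ be a point of $Z_\varphi\setminus O$. As $f(y)=0$, it lifts to a point $y_0$ of $\cX_0$. By Lemma \ref{lem:critical}, $df$ is non-zero in $H^0(y^*\mathbb{L}_\cX)$. Hence the fiber at $y_0$ of the map $\partial$ in Lemma \ref{lem:connection} ii) is zero. As $u=\partial\circ\theta$, the element $u$ vanishes in $H^2(y_0^*\cA_0)$. So it acts by zero on the cohomology of $y_0^*\underline{\Hom}(A_0,A_0')$. The fiber $y^*\cA'$ is an extension of this complex by its shift, compatibly with $u$. Therefore $u^2$ kills $H^\bullet(y^*\cA')$, and $y^*\cB'=0$.

 Finally we prove iii). Since $u$ is a $\QCoh(\cX)$-linear transformation of the identity, the left and right multiplications by $u$ on $\cA$ agree. So $u$ is central in $H^\bullet(x^*\cA)$, and $D^\bullet=H^\bullet(x^*\cA)[u^{-1}]$ is an algebra.

 As $f$ vanishes on $BH$, the stack $\cY=BH\times_\cX\cX_0$ is the product of $BH$ and $\Spec(\Lambda\otimes_{\Lambda[f]}\Lambda)$. By base change, $H^\bullet(x^*\cA)$ is the cohomology of the $H$-equivariant algebra $\cA_0|_\cY$. By Lemma \ref{lem:connection} i), the Atiyah class of this algebra is the commutator with the image of $\theta_{A_0}$. The component of the Atiyah class along the projection $M_\cY\to\h^*$ is the action of $\h$. The corresponding component of $\theta_{A_0}$ is thus an $H$-equivariant linear map $\nu\colon\h\to H^0(x^*\cA)$ such that $v$ acts by $[\nu(v),-]$. In particular $[\nu(v),\nu(v')]=v\cdot\nu(v')=\nu([v,v'])$. We compose $\nu$ with the map to $D^0$.
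\end{proof}

Let $\jmath\colon\mathcal{U}\to\cX$ be the complement of $[(\overline{O}\setminus O)/\hG]$. Over a noetherian ring, a complex whose fibers vanish at all points of an open set is zero on that set. If its fibers vanish at all points of a closed set, its local cohomology along that set is zero (\cite[\S 2]{Nee}). So Proposition \ref{prop:localization} ii) implies that
\begin{equation}\label{eq:support}
 \cB'=R\jmath_*\jmath^*\cB',\quad\text{and $\jmath^*\cB'$ vanishes outside the closed substack $[O/\hG]$ of $\mathcal{U}$.}
\end{equation}
In particular $\cB'=0$ if $O$ is empty.

\section{$L$-parameters of discrete series representations}
We need the following standard bound for Harish-Chandra bimodules.

\begin{lem}\label{lem:HC}
 Let $H^\circ$ be a connected reductive group with maximal torus $T$ and Lie algebra $\h$. Let $D$ be a $U(\h)$-bimodule whose adjoint action comes from an algebraic action of $H^\circ$ with finite multiplicities. Assume that an ideal $\mathfrak{j}$ of finite codimension in the center $\mathfrak{z}$ of $U(\h)$ kills $D$ on both sides. Then there is a finite-dimensional representation $D_1$ of $H^\circ$ such that
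 \[
  \dim(D\otimes W)^{H^\circ}\le\dim(\mathfrak{z}/\mathfrak{j})\cdot\dim(D_1\otimes W)^T
 \]
 for every finite-dimensional representation $W$ of $H^\circ$.
\end{lem}

\begin{proof}
 There are only finitely many simple Harish-Chandra bimodules with given left and right central characters (\cite[\S 5]{BG}). So only finitely many are killed by $\mathfrak{j}$ on both sides. Choose an $\h$-type in each of them, and let $D_1$ be the sum of the corresponding isotypic parts of $D$. Then $U(\h)D_1$ is a sub-bimodule of $D$. The quotient contains none of the chosen types, so it has no simple subquotient and is zero. Hence $D$ is a quotient of $U(\h)/\mathfrak{j}U(\h)\otimes D_1$. By Kostant's theorem \cite{Kos}, $U(\h)/\mathfrak{j}U(\h)$ is isomorphic to $(\mathfrak{z}/\mathfrak{j})\otimes\cO(H^\circ/T)$ as a representation of $H^\circ$. The bound follows by Frobenius reciprocity.
\end{proof}

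\begin{prop}\label{prop:upper}
 In the situation of Section \ref{sec:localization}, assume that $O\neq\emptyset$ and that $H=S_\phi$ is infinite. Then $\dim H^0(\cX,\g^{\otimes n}\otimes\cB)=o((\dim\g)^n)$.
\end{prop}

\begin{proof}
 We regard $x$ as a closed immersion into $\mathcal{U}$. Let $W$ be a finite-dimensional representation of $H$. Since $Z$ is smooth along $O$, the sheaf $x_*W$ is perfect. Since $\mathcal{U}$ is the quotient of a quasi-affine scheme by $\hG$, every perfect complex on it lies in the thick subcategory generated by the bundles attached to representations of $\hG$. Hence, by \eqref{eq:support} and Proposition \ref{prop:localization} i), the spaces
 \begin{equation}\label{eq:fiber}
  H^j(\mathcal{U},x_*W\otimes\cB)=(D^j\otimes W)^H
 \end{equation}
 are finite-dimensional. So each $D^j$ has finite multiplicities for $H$, and thus for its identity component $H^\circ$.

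 By Proposition \ref{prop:localization} iii), $\nu$ makes $D^j$ a $U(\h)$-bimodule whose adjoint action is the given one. It maps the center of $U(\h)$ into the finite-dimensional algebra $(D^0)^{H^\circ}$. Therefore Lemma \ref{lem:HC} applies to each $D^j$.

 We next bound $\cB$ by its fiber. Let $c$ be the codimension of $O$ in $Z$. The local cohomology of $\cO_{\mathcal{U}}$ along $BH$ is $\mathcal{F}[-c]$ for a quasi-coherent sheaf $\mathcal{F}$. By \eqref{eq:support}, the map $\mathcal{F}[-c]\otimes\cB\to\cB$ is an isomorphism on $\mathcal{U}$. Hence the section $1\in H^0(\mathcal{U},\cB)$ lifts to $\mathcal{F}'[-c]\otimes\cB$ for some coherent subsheaf $\mathcal{F}'\subset\mathcal{F}$. Using the left $\cA$-module structure, we see that the map $\cA\to\cB$ factors through $\mathcal{F}'[-c]\otimes\cB$ on $\mathcal{U}$. For every $V$, the image of
 \[
  H^\bullet(\mathcal{U},V\otimes\mathcal{F}'[-c]\otimes\cB)\longrightarrow H^\bullet(\mathcal{U},V\otimes\cB)=H^\bullet(\cX,V\otimes\cA)[u^{-1}]
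 \]
 thus contains the image of $H^\bullet(\cX,V\otimes\cA)$. It is also stable under $u^{-1}$, so this map is surjective.

 The sheaf $\mathcal{F}'$ has a finite filtration whose associated graded sheaf is $x_*W$, for a finite-dimensional $W$ independent of $V$. Let $T$ be a maximal torus of $H^\circ$. By \eqref{eq:fiber} and Lemma \ref{lem:HC}, there are a constant $C_1$ and a finite-dimensional representation $W_1$ of $T$ such that, for all $V$,
 \[
  \dim H^0(\cX,V\otimes\cB)\le\dim(D^{-c}\otimes W\otimes V)^H\le C_1\dim(W_1\otimes V)^T.
 \]
 If $T_c$ is the maximal compact subgroup of $T(\mathbb{C})$, then
 \[
  \frac{\dim(W_1\otimes\g^{\otimes n})^T}{(\dim\g)^n}=\int_{T_c}\Tr(t;W_1)\Bigl(\frac{\Tr(t;\g)}{\dim\g}\Bigr)^ndt.
 \]
 We have $\lvert\Tr(t;\g)\rvert<\dim\g$ unless $t$ lies in the finite group $Z(\hG)$. As $H$ is reductive and infinite, $T$ has positive dimension. Hence the integral tends to $0$.
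\end{proof}

From now on $G$ is an arbitrary connected reductive group over $F$.

\begin{thm}\label{thm:main}
 For every irreducible essentially square-integrable representation $\pi$ of $G(F)$, there is a discrete $L$-parameter $\phi_\pi$ with $\phi_\pi^{\mathrm{ss}}=\varphi_\pi$. It is unique up to $\hG$-conjugacy.
\end{thm}

\begin{proof}
 The case of a torus is clear. Assume next that $G$ is semisimple and non-trivial. By Proposition \ref{prop:localization} i) and Theorem \ref{thm:lower}, there is a constant $C_0>0$ such that
 \[
  \dim H^0(\cX,\g^{\otimes n}\otimes\cB)\ge\chi_\pi(\g^{\otimes n})\ge C_0(\dim\g)^n
 \]
 for large $n$. In particular $\cB\neq0$, so $O$ is not empty. Let $\phi$ be the parameter \eqref{eq:phi}. By Proposition \ref{prop:upper}, $S_\phi$ is finite. So $\phi$ is discrete.

 In general, the restriction of $\pi$ to $G_{\mathrm{der}}(F)$ is a finite direct sum of irreducible square-integrable representations. The parameter of each of them is the image of $\varphi_\pi$ in $\LG/Z(\hG)^\circ$. By the previous case, this image is the semisimplification of a discrete parameter $\phi'$. The homomorphism $\phi'|_{\SL_2}$ lifts uniquely to $\xi\colon\SL_2\to\hG$. By this uniqueness, $\varphi_\pi(w)\xi(d_w)^{-1}$ centralizes $\xi$. Hence \eqref{eq:phi} defines a parameter $\phi_\pi$ which lifts $\phi'$ and has semisimplification $\varphi_\pi$. It is discrete because $S_{\phi'}$ is finite.

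 Finally, let $\phi$ be any discrete parameter with $\phi^{\mathrm{ss}}=\varphi_\pi$. Some power of $\phi(\sigma)$ lies in $S_\phi$, so some power is central. Hence the neutral element of $\phi|_{\SL_2}$ is the element $h$ of Section \ref{sec:localization}, formed in $\Lie\hG_{\mathrm{der}}$. As in Lemma \ref{lem:critical} i), the nilpotent element $N$ of $\phi$ then lies in the open orbit of the centralizer of $\varphi_\pi$ in $\g_+$. Since $\varphi_\pi$, $h$ and $N$ determine $\phi$, the uniqueness follows.
\end{proof}

Now let $\pi$ be any irreducible representation. By the Langlands classification and Harish-Chandra's description of the tempered representations, there are a Levi subgroup $L$ and an essentially square-integrable representation $\pi_L$ of $L(F)$ such that $\pi$ is the Langlands quotient of a direct summand of a representation parabolically induced from $\pi_L$. The pair $(L,\pi_L)$ is unique up to conjugacy. We define $\phi_\pi$ as the composite of $\phi_{\pi_L}$ and ${}^LL\hookrightarrow\LG$.

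\begin{cor}\label{cor:LLC}
 The parameter $\phi_\pi$ is relevant for $G$, and $\phi_\pi^{\mathrm{ss}}=\varphi_\pi$. It is discrete if and only if $\pi$ is essentially square-integrable, and bounded if and only if $\pi$ is tempered.
\end{cor}

\begin{proof}
 Since $\phi_{\pi_L}$ is discrete, ${}^LL$ is a minimal Levi subgroup containing the image of $\phi_\pi$. So $\phi_\pi$ is relevant, and it is discrete if and only if $L=G$. The equality $\phi_\pi^{\mathrm{ss}}=\varphi_\pi$ follows from the compatibility with parabolic induction.

 The representation $\pi$ is tempered if and only if the central character of $\pi_L$ is unitary on $Z(L)^\circ(F)$. The parameter of this character is the image of $\phi_{\pi_L}$ in ${}^L(Z(L)^\circ)$. A discrete parameter for $L$ is bounded modulo $Z(\widehat{L})$, so it is bounded if and only if this image is bounded.
\end{proof}

The last assertion of the next corollary is a $p$-adic counterpart of a ramification theorem of \cite{GHS}.

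\begin{cor}
 Let $\pi$ be irreducible and essentially square-integrable. If $\varphi_\pi(W_F)$ is bounded modulo $Z(\hG)$, then $\varphi_\pi$ is discrete and $\pi$ is supercuspidal. If moreover $G$ is not a torus, then $\Ad\circ\varphi_\pi$ is ramified.
\end{cor}

\begin{proof}
 The assumption means that $h=0$. So $\phi_\pi$ is trivial on $\SL_2$, and $\varphi_\pi$ is discrete. It therefore factors through no proper Levi subgroup, and $\pi$ is supercuspidal. For the last assertion, recall that an automorphism of a non-zero semisimple Lie algebra has a non-zero fixed vector.
\end{proof}

We conclude with the application to the cohomology of local shtuka spaces.

\begin{thm}\label{thm:Kottwitz}
 Let $G$ be semisimple, $\pi$ an irreducible square-integrable representation of $G(F)$, $b\in B(G)$ basic, and $\rho$ an irreducible representation of $G_b(F)$. There is a virtual representation $\delta_{\pi,\rho}$ of $S_{\phi_\pi}$ such that
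 \[
  \sum_j(-1)^j\Ext^j_{G(F)}\bigl(\pi,H_{b,V}[\rho]\bigr)=\Hom_{S_{\phi_\pi}}(\delta_{\pi,\rho},V\circ\varphi_\pi)
 \]
 as virtual representations of $W_E$, for all $E$ and $V$ as in Section \ref{sec:FS}.
\end{thm}

\begin{proof}
 Put $A'=i_{b*}\rho$. The left hand side is the alternating sum of the groups $\Ext^j(A,T_VA')$. If $R^{\hG}$ acts on $A$ and $A'$ by different characters, these groups vanish, and we take $\delta_{\pi,\rho}=0$. Otherwise we use the complex $\cB'$ of Section \ref{sec:localization}.

 The group $H=S_{\phi_\pi}$ is finite. So $\dim O=\dim Z$, and $O$ is open in $Z$ by Lemma \ref{lem:critical} i). By \eqref{eq:support}, we have $\cB'=Rx_*x^*\cB'$, and hence
 \[
  H^j(\cX,V\otimes\cB')=\bigl(V\otimes H^j(x^*\cB')\bigr)^H.
 \]
 Every irreducible representation of $H$ occurs in some $V$, so $H^j(x^*\cB')$ is finite-dimensional. Put $\delta_{\pi,\rho}=H^0(x^*\cB')^*-H^1(x^*\cB')^*$.

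 The group $W_E$ acts on the factor $V$ through $x(1,N)$. The filtration of $V$ by the eigenvalues of $h$ is stable under $H\times W_E$, and $W_E$ acts on the graded space through $\varphi_\pi$. The formula now follows from Proposition \ref{prop:localization} i).
\end{proof}

\begin{rem}
 The functional $\EP(\pi,-)$ takes the value $1$ on $\pi$. It vanishes on the other irreducible tempered representations and on all properly induced representations. So Theorem \ref{thm:Kottwitz} concerns the coefficient of $\pi$ in the cohomology modulo induced representations. This is the quantity that \cite{Mie} computes for the Lubin-Tate tower without the action of the Weil group.
\end{rem}

\end{document}
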